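\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\def\R{\mathbb{R}}
\def\He{\mathbb{H}}
\def\D{\mathcal{D}}
\def\T{\mathcal{T}}
\def\Haus{\mathcal{H}}
\def\e{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\card}{card}

\begin{document}

\title[Lipschitz parameterization by cubes]{Lipschitz parameterization by cubes and a logarithmic threshold for rectifiable measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which sets and measures can be covered by Lipschitz images of $[0,1]^m$ when $m\geq 2$. First we prove that a compact set in a doubling geodesic space lies in such an image if it carries a finite measure $\mu$ for which $\int_0^1\mu(B(x,r))^{-1/m}\,dr$ is bounded on the set. Then we show that this condition is also necessary in the Heisenberg group, which solves the $m$-dimensional traveling salesman problem there for all compact sets and all Radon measures. It is necessary as well for Euclidean sets that are porous on lines. Finally, we determine which lower density bounds force a measure on $\R^n$ to be $m$-rectifiable. By a theorem of Azzam and Mourgoglou from 2016, a doubling measure on $\R^n$ with positive lower $1$-density is $1$-rectifiable. The analogous statement is false for every $2\leq m<n$. It becomes true when $r^m$ is replaced by $r^m\log^{m-1}(1/r)$, and the exponent $m-1$ cannot be lowered.
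\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Lipschitz images of the interval are well understood. The traveling salesman theorem of Jones \cite{Jones} and Okikiolu \cite{Ok} decides by a single multiscale sum whether a set in $\R^n$ lies on a rectifiable curve, and Li \cite{Li} proved a counterpart in Carnot groups. The measures carried by rectifiable curves have been identified in both settings \cite{BS17,BLZ}. The corresponding questions for $[0,1]^m$, $m\geq 2$, are basic open problems of geometric measure theory; see the survey \cite{Badger}. Following Federer, we call a measure \emph{$m$-rectifiable} if it is carried by countably many Lipschitz images of subsets of $[0,1]^m$, and \emph{purely $m$-unrectifiable} if every such image is a null set. For measures $\mu\ll\Haus^m$ there is a rich theory (e.g.~\cite{Preiss}), but much less is known without absolute continuity.

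The best general sufficient conditions that we know of are due to Balka and Keleti \cite{BK} and to Badger and Schul \cite{BS25}. The former showed that a compact metric space of upper box dimension less than $m$ is a Lipschitz image of a subset of $[0,1]^m$. The latter packed equal cubes into larger cubes to parameterize the leaves of a tree of sets, under a summability condition on the maximal branching and diameter at each level. They deduced that a measure is $m$-rectifiable where its upper local dimension is less than $m$. In the other direction, Lipschitz images have finite $m$-dimensional packing content (see e.g.~\cite{BKV}), and $m$-rectifiable measures have positive lower $m$-density. What remains is the critical case, in which the dimension equals $m$.

We approach the critical case through a method that Badger and Vellis \cite{BV} used to build H\"older curves. They view the attractor of an iterated function system as the set of leaves of a tree, and reserve for each vertex an interval long enough to pay for all of its descendants. We show that such reservations can also be made in $\R^m$, without losing a constant factor at each generation. The resulting condition involves a quantity from the theory of majorizing measures of Fernique and Talagrand (see \cite{Tal}). For a compact metric space $K$, put
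\begin{equation}\label{e:M}
U_\mu(x):=\int_0^{\diam K}\frac{dr}{\mu(B(x,r))^{1/m}},\qquad M_m(K):=\inf_\mu\,\sup_{x\in K}U_\mu(x),
\end{equation}
where $\mu$ ranges over Borel probability measures on $K$. Up to constants, $M_m(K)$ can be computed by an explicit recursion over the cubes of $K$; see \S\ref{sec:prelim}. The pointwise version of the condition $M_m(K)<\infty$ is
\begin{equation}\label{e:dini}
\int_0^1\frac{dr}{\mu(B(x,r))^{1/m}}<\infty.
\end{equation}
Throughout the paper, $m\geq 2$ is an integer.

\begin{thm}[Lipschitz parameterization]\label{thm:param}
Let $K$ be a compact doubling metric space with $M_m(K)<\infty$. Then there are a compact set $E\subset[0,1]^m$ and a surjection $f:E\to K$ with $\Lip f\leq C M_m(K)$, where $C$ depends only on $m$ and the doubling constant. If $K$ lies in a geodesic space $X$, then $f$ extends to a map $[0,1]^m\to X$ with the same bound.
\end{thm}

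Our main result is that in the first Heisenberg group $\He$, with its Carnot--Carath\'eodory metric, there is no other way to lie in a Lipschitz image of a cube. The case $m\geq 5$ of the problem is degenerate, because $\He$ has dimension $4$. To our knowledge, no characterization was known for any of $m=2,3,4$.

\begin{thm}[traveling salesman theorem for cubes in $\He$]\label{thm:heis}
A compact set $K\subset\He$ is contained in the image of a Lipschitz map $[0,1]^m\to\He$ if and only if $M_m(K)<\infty$, and the least possible Lipschitz constant is comparable to $M_m(K)$. A Radon measure $\mu$ on $\He$ is carried by countably many Lipschitz images of $[0,1]^m$ if and only if \eqref{e:dini} holds at $\mu$-a.e.~$x$.
\end{thm}

The same is true in every complete, doubling, geodesic, purely $2$-unrectifiable space. In $\R^n$ it is not, as a piece of an $m$-plane shows. However, the condition is still necessary for sets that stay away from line segments. We say that $K\subset\R^n$ is \emph{$\e$-porous on lines} if every segment $S$ contains a point at distance at least $\e\diam S$ from $K$. Uniformly disconnected sets and the von Koch curve are examples.

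\begin{thm}[sets porous on lines]\label{thm:porous}
Let $K\subset\R^n$ be compact and $\e$-porous on lines. Then $K$ is contained in the image of a Lipschitz map $[0,1]^m\to\R^n$ if and only if $M_m(K)<\infty$, and the least possible Lipschitz constant is comparable to $M_m(K)$, with constants depending on $m,n,\e$. A Radon measure $\mu$ carried by countably many sets porous on lines is $m$-rectifiable if and only if \eqref{e:dini} holds at $\mu$-a.e.~$x$.
\end{thm}

Let us indicate why the exponent $1/m$ appears. To separate a piece of the target from its neighbors by a distance $\ell$, a Lipschitz map must surround the preimage of that piece by a moat of width about $\ell$. By the Brunn--Minkowski inequality, the moat increases the $m$-th root of the volume by about $\ell$. Thus volumes add across siblings, while side lengths add across generations. To prove Theorem \ref{thm:param}, we find a class of regions with nearly optimal perimeter that is stable both under digging a moat and under division into parts of prescribed volumes (see \S\ref{sec:param}). To prove Theorems \ref{thm:heis} and \ref{thm:porous}, we show that moats cannot be avoided, even when the set is connected. In $\He$ we use a factorization theorem of Wenger and Young (see \S\ref{sec:heis}). In $\R^n$ we apply the Jones--Okikiolu theorem along lines in the domain (see \S\ref{sec:euclid}).

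As an application, in \S\ref{sec:density} we determine which lower bounds on the mass of balls imply rectifiability.

\begin{thm}[optimal density condition]\label{thm:gauge}
Let $2\leq m<n$. Let $h:(0,1]\to(0,\infty)$ be nondecreasing, with $h(r)/r^m$ nonincreasing. The following are equivalent.
\begin{enumerate}
\item Every Radon measure $\mu$ on $\R^n$ with $\liminf_{r\downarrow0}\mu(B(x,r))/h(r)>0$ at $\mu$-a.e.~$x$ is $m$-rectifiable.
\item $\int_0^1h(r)^{-1/m}\,dr<\infty$.
\end{enumerate}
\end{thm}

For instance, the gauge $r^m\log^\beta(1/r)$ suffices precisely when $\beta>m$. One expects to need less for doubling measures. Indeed, Azzam and Mourgoglou \cite{AM} proved that a doubling measure with connected support is $1$-rectifiable if and only if its lower $1$-density is positive almost everywhere. Singular $m$-rectifiable doubling measures were constructed in \cite{GKS} for $m=1$ and in \cite{BS25} for $m\geq2$, which raises the question of whether positive lower $m$-density is again the criterion. The answer is no, and the correct gauge is as follows.

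\begin{thm}[threshold for doubling measures]\label{thm:doubling}
Let $2\leq m<n$.
\begin{enumerate}
\item A doubling measure $\mu$ on $\R^n$ is $m$-rectifiable provided that
\[\liminf_{r\downarrow0}\frac{\mu(B(x,r))}{r^m\log^{m-1}(1/r)}>0\quad\text{at $\mu$-a.e.~$x$}.\]
\item For every $\beta<m-1$, there is a purely $m$-unrectifiable doubling measure $\mu$ on $\R^n$ such that
\[\lim_{r\downarrow0}\frac{\mu(B(x,r))}{r^m\log^{\beta}(1/r)}=\infty\quad\text{at $\mu$-a.e.~$x$}.\]
\end{enumerate}
\end{thm}

We do not characterize arbitrary subsets of Lipschitz images of $[0,1]^m$ in $\R^n$. For those, Theorem \ref{thm:param} and Proposition \ref{p:zeta} give a sufficient and a necessary condition, and closing the gap between them remains an open problem. We also stress that Theorem \ref{thm:heis} concerns maps defined on the whole cube. Unlike in $\R^n$, a Lipschitz map from a subset of the cube into $\He$ need not extend.

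\section{Preliminaries}\label{sec:prelim}

We write
\[p:=1-1/m,\]
so that $m$ and $1/p$ are conjugate exponents. Balls $B(x,r)$ are closed, $|A|$ is the Lebesgue measure of $A$, and $\omega_m$ is the volume of the unit ball in $\R^m$. A metric space is \emph{doubling} if every ball is covered by a bounded number of balls of half the radius. A nonzero Radon measure on $\R^n$ is \emph{doubling} if $\mu(B(x,2r))\leq C\mu(B(x,r))$ for all $x$ and $r$. Unless noted otherwise, implicit constants depend only on $m$ and the doubling constant of the space. We use the Brunn--Minkowski inequality in the following form: if $A\subset\R^m$ is nonempty, bounded, and open or closed, then its $t$-neighborhood $A_t$ satisfies
\begin{equation}\label{e:BM}
|A_t|^{1/m}\geq |A|^{1/m}+\omega_m^{1/m}t.
\end{equation}

\subsection{Trees and flows}
Let $\T$ be a rooted tree in which each vertex has a finite, nonzero number of children. We write $u\prec v$ if $u$ is a child of $v$. A \emph{ray} is an infinite path descending from the root. A \emph{flow} is a function $w:\T\to[0,1]$ with $w(\mathrm{root})=1$ and $w(v)=\sum_{u\prec v}w(u)$. Given $a:\T\to[0,\infty)$, define
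\[\Lambda(a):=\sup_{\text{flows }w}\ \sum_{v\in\T}a(v)w(v)^p.\]

\begin{lem}\label{l:tree} Let $0\leq t<\infty$.
\begin{enumerate}
\item $\Lambda(a)\leq t$ if and only if there is $L:\T\to[0,\infty)$ with $L(\mathrm{root})\leq t$ and
\begin{equation}\label{e:rec}
L(v)\geq a(v)+\Big(\sum_{u\prec v}L(u)^m\Big)^{1/m}\quad\text{for all }v\in\T.
\end{equation}
\item If $a>0$ and $\Lambda(a)\leq t$, then there is a flow $w>0$ such that $\sum_{v}a(v)w(v)^{-1/m}\leq t$ along every ray.
\end{enumerate}
\end{lem}

\begin{proof}
Let $L(v)$ be the quantity $\Lambda(a)$ for the subtree rooted at $v$. A flow on that subtree is given by a probability vector $(s_u)_{u\prec v}$ and a flow on the subtree of each child. Hence $L(v)=a(v)+\sup_s\sum_{u\prec v}s_u^pL(u)$. By the sharp form of H\"older's inequality, this is \eqref{e:rec} with equality. If $\Lambda(a)\leq t$, then all the values $L(v)$ are finite. Conversely, \eqref{e:rec} and H\"older's inequality give
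\[L(v)w(v)^p\geq a(v)w(v)^p+\sum_{u\prec v}L(u)w(u)^p\]
for every flow $w$. Summing over the first $N$ generations and letting $N\to\infty$ proves (1).

For (2), note that $L>0$, and define $w(u):=w(v)L(u)^m/\sum_{u'\prec v}L(u')^m$ for $u\prec v$. Then \eqref{e:rec} reads $L(v)w(v)^{-1/m}\geq a(v)w(v)^{-1/m}+L(u)w(u)^{-1/m}$, which telescopes along a ray.
\end{proof}

\subsection{Cubes and majorizing measures}\label{sec:cubes}
Let $K$ be a compact doubling metric space with $\diam K>0$, and put $\ell_k:=8^{-k}\diam K$. By \cite[Theorem 2.1]{KRS}, after shifting the index, there are finite Borel partitions $\D_0=\{K\},\D_1,\D_2,\dots$ of $K$, each refining the previous one, such that
\begin{itemize}
\item each $Q\in\D_k$ is nonempty and has $\diam Q\leq\ell(Q):=\ell_k$;
\item each ball of radius $\ell_k$ meets a bounded number of members of $\D_k$.
\end{itemize}
The disjoint union $\D$ of the families $\D_k$ is a tree, whose vertices we call the \emph{cubes of $K$}. Choose a point $x_Q$ in each $Q\in\D$. Let $Q_k(x)$ be the member of $\D_k$ containing $x$. Every ray converges to a point of $K$, and this defines a continuous map from the space of rays onto $K$.

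\begin{prop}\label{p:equiv}
For a Borel probability measure $\mu$ on $K$, let $I(\mu):=\int U_\mu\,d\mu$. Then $I(\mu)\leq7\Lambda(\ell)$, and
\[M_m(K)\simeq\Lambda(\ell)\simeq\sup\{I(\mu):\mu\text{ is finitely supported}\}.\]
\end{prop}

\begin{proof}
Suppose that $w$ is a flow and $\mu$ is a measure with $\mu(\overline Q)\geq w(Q)$ for all $Q$. Since $\overline{Q_k(x)}\subset B(x,\ell_k)$,
\begin{equation}\label{e:U}
U_\mu(x)\leq7\sum_{k\geq1}\ell_k\,w(Q_k(x))^{-1/m}.
\end{equation}
Taking $w(Q)=\mu(Q)$ and integrating gives $I(\mu)\leq7\Lambda(\ell)$. The flow in Lemma \ref{l:tree}(2) defines a measure on rays, whose image $\mu$ in $K$ satisfies $\mu(\overline Q)\geq w(Q)$. So \eqref{e:U} also gives $M_m(K)\leq7\Lambda(\ell)$.

For the reverse bounds, let $S_N(\mu):=\sum_{k\leq N}\sum_{Q\in\D_k}\ell(Q)\mu(Q)^p<\infty$. Every flow agrees up to generation $N$ with a finitely supported measure, so $\Lambda(\ell)$ is the supremum of $S_N(\mu)$ over all $N$ and all such $\mu$. For $Q\in\D_k$, let $Q^*$ be the union of the members of $\D_k$ within distance $\ell_k$ of $Q$. Let $\nu$ be another probability measure. Because $B(x,\ell_k)\subset Q_k(x)^*$, we have $\sum_k\ell_k\nu(Q_k(x)^*)^{-1/m}\leq\frac87U_\nu(x)$. By subadditivity of $t^p$ and bounded overlap, $\sum_{Q\in\D_k}\nu(Q^*)^p\lesssim\sum_{Q\in\D_k}\nu(Q)^p$. Summing over the cubes of generation at most $N$ with $\mu(Q)>0$, H\"older's inequality yields
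\[S_N(\mu)\leq\Big(\sum_Q\frac{\ell(Q)\mu(Q)}{\nu(Q^*)^{1/m}}\Big)^p\Big(\sum_Q\ell(Q)\nu(Q^*)^p\Big)^{1/m}\lesssim\Big(\int U_\nu\,d\mu\Big)^pS_N(\nu)^{1/m}.\]
The choice $\nu=\mu$ shows that $S_N(\mu)\lesssim I(\mu)$. Next, if $U_\nu\leq t$ on $K$, then $S_N(\nu)\lesssim I(\nu)\leq t$, and the display gives $S_N(\mu)\lesssim t$ for all $\mu$. Thus $\Lambda(\ell)\lesssim M_m(K)$.
\end{proof}

In particular, $M_m(K)\lesssim\sum_k\ell_k(\card\D_k)^{1/m}$, which is finite if the upper box dimension of $K$ is less than $m$. The next lemma passes between sets and measures.

\begin{lem}\label{l:dini}
Let $\mu$ be a Radon measure on a complete doubling metric space $X$, and let $G$ be the set of points at which \eqref{e:dini} holds.
\begin{enumerate}
\item $G$ is a countable union of compact sets $K$ with $M_m(K)<\infty$.
\item If $K\subset X$ is compact and $M_m(K)<\infty$, then $\mu(K\setminus G)=0$.
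\end{enumerate}
\end{lem}

\begin{proof}
Fix $x_0\in X$. Let $G_j$ be the set of $x\in B(x_0,j)$ at which the integral in \eqref{e:dini} is at most $j$. Since $x\mapsto\mu(B(x,r))$ is upper semicontinuous, Fatou's lemma shows that $G_j$ is closed, hence compact. Suppose it is nonempty. Choose a Borel map $q:X\to G_j$ with $d(y,q(y))\leq2\dist(y,G_j)$. (Off $G_j$, take the first admissible point in a fixed dense sequence.) Let $\nu$ be the image under $q$ of the restriction of $\mu$ to $B(x_0,j+1)$. For $x\in G_j$ and $r\leq1$, we have $\nu(B(x,3r))\geq\mu(B(x,r))$, and also $\mu(B(x,1))^{-1/m}\leq j$. Hence $U_\nu\leq3j+j\diam G_j$ on $G_j$. Normalizing $\nu$ proves (1).

In (2), we may assume that $\mu(K)>0$ and $\diam K>0$. The normalized restriction $\mu'$ of $\mu$ to $K$ has $I(\mu')<\infty$ by Proposition \ref{p:equiv}. Thus $U_{\mu'}$ is finite almost everywhere, and \eqref{e:dini} holds wherever it is finite.
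\end{proof}

\section{Lipschitz parameterization by cubes}\label{sec:param}

Two equal cubes do not fit in a cube of twice their volume, so reserving a single cube of $\R^m$ for each vertex would cost a constant factor in each generation. We instead reserve an ordered list of cubes, which can be cut anywhere, like an interval.

\subsection{Strings of cubes}
Put $P:=2^m$. Consider closed axis-parallel cubes in $\R^m$ with mutually disjoint interiors. A sequence of such cubes, which may be empty, finite or infinite, is \emph{descending} if its side lengths satisfy
\[s_1\geq s_2\geq\cdots\qquad\text{and}\qquad s_{i+P}\leq s_i/2\quad\text{whenever $s_{i+P}$ is defined}.\]
The reverse of a descending sequence is \emph{ascending}. A \emph{string} $S$ is an ascending sequence followed by a descending sequence, all the cubes having disjoint interiors. Let $\vol S$ be their total volume. Since $m\geq2$, the side lengths in a string satisfy
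\begin{equation}\label{e:perim}
\sum s^{m-1}\leq4P\max s^{m-1}\leq4P(\vol S)^p.
\end{equation}

\begin{lem}[cutting]\label{l:cut}
Let $S$ be a string, and let $V_1,\dots,V_N>0$ satisfy $\sum V_i\leq\vol S$. Then there are strings $S_1,\dots,S_N$ with $\vol S_i=V_i$, all of whose cubes are contained in cubes of $S$ and have mutually disjoint interiors.
\end{lem}

\begin{proof}
By induction, it suffices to cut $S$ into two strings of volumes $V$ and $\vol S-V$, where $0<V<\vol S$. There is a cube $C$ in $S$, say of side $s$, such that the cubes before $C$ have total volume $V-ts^m$ with $0\leq t<1$. Write $t=\sum_{j\geq1}a_jP^{-j}$ in base $P$. Divide $C$ into $P$ congruent subcubes. Put $a_1$ of them in a family $C^-$ and $P-1-a_1$ of them in a family $C^+$, and repeat with the remaining subcube and the digit $a_2$, and so on. The families have volumes $ts^m$ and $(1-t)s^m$. Each contains fewer than $P$ cubes of side $2^{-j}s$ for each $j\geq1$. Order $C^-$ to be descending and $C^+$ to be ascending.

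Suppose that $C$ lies in the ascending part of $S$; the other case is symmetric. Write $S=A'CA''D$, where $A'CA''$ is ascending and $D$ is descending. Then $A'C^-$ is a string of volume $V$. The cubes of $C^+$ have side at most $s/2$ and those of $A''$ have side at least $s$, so $C^+A''$ is ascending. Thus $C^+A''D$ is a string as well.
\end{proof}

\begin{lem}[shrinking]\label{l:shrink}
Let $S$ be a nonempty string and let $\rho>0$. Replace each cube of side $s>2\rho$ by the concentric cube of side $s-2\rho$, and discard the other cubes. The result $S^\rho$ is a finite string, and
\[(\vol S^\rho)^{1/m}\geq(\vol S)^{1/m}-c_m\rho,\qquad c_m:=8mP.\]
\end{lem}

\begin{proof}
The inequality $s'\leq s/2$ implies $s'-2\rho\leq(s-2\rho)/2$, so $S^\rho$ is a string, and it is clearly finite. A cube of side $s$ loses volume at most $2m\rho s^{m-1}$. Hence $\vol S^\rho/\vol S\geq1-c_m\rho(\vol S)^{-1/m}$ by \eqref{e:perim}. The claim follows because $t^{1/m}\geq t$ on $[0,1]$.
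\end{proof}

\subsection{Parameterization (Proof of Theorem \ref{thm:param})}
We may assume that $\diam K>0$. By Proposition \ref{p:equiv} and Lemma \ref{l:tree}, there is a function $L$ on $\D$ that satisfies \eqref{e:rec} with $a=\ell$ and has $L(K)\lesssim M_m(K)$. It suffices to construct an $8$-Lipschitz map with domain in $\Omega:=[0,c_mL(K)]^m$ and then rescale.

We assign to each $Q\in\D$ a string $S_Q$ of volume $(c_mL(Q))^m$. Let $S_K$ consist of the single cube $\Omega$. Given $S_Q$, Lemma \ref{l:shrink} and \eqref{e:rec} give
\[\vol S_Q^{\ell(Q)}\geq c_m^m(L(Q)-\ell(Q))^m\geq\sum_{R\prec Q}(c_mL(R))^m.\]
Thus Lemma \ref{l:cut} provides the strings $S_R$, $R\prec Q$, inside $S_Q^{\ell(Q)}$. Let $E_Q$ be the union of the cubes of $S_Q^{\ell(Q)}$, a nonempty compact set, and let
\[N_Q:=\{y\in\R^m:\dist(y,E_Q)<\ell(Q)\}.\]
The set $N_Q$ lies in the union of the interiors of the cubes of $S_Q$. Therefore:
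\begin{enumerate}
\item[(P1)] If $R\prec Q$, then $E_R\subset\overline{N_R}\subset E_Q$.
\item[(P2)] For each $k$, the sets $N_Q$, $Q\in\D_k$, are mutually disjoint.
\end{enumerate}

Put $E:=\bigcap_k\bigcup_{Q\in\D_k}E_Q$. By (P1) and (P2), the cubes $Q$ with $y\in E_Q$ form a ray for each $y\in E$. Let $f(y)\in K$ be the limit of this ray. By compactness every ray arises in this way, so $f(E)=K$. Suppose that the rays of $y$ and $y'$ differ, and let $Q$ be their last common cube. Then $d(f(y),f(y'))\leq\ell(Q)$, while $|y-y'|\geq\ell(Q)/8$ by (P2). Hence $f$ is $8$-Lipschitz.

Now suppose that $K$ lies in a geodesic space $X$. We follow the scheme of \cite[\S3.2]{BV}, in which the approximating maps are constant on the reserved regions. (Maps of this kind also appear in \cite{Kaufman,HT}.) For $R\prec Q$, let $\gamma_R:[0,\ell(R)]\to X$ be an $8$-Lipschitz path from $x_R$ to $x_Q$. Define $f_k:\Omega\to X$ by $f_0\equiv x_K$ and
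\[f_k(y):=\begin{cases}\gamma_R(\dist(y,E_R))&\text{if $y\in N_R$ for some $R\in\D_k$},\\ f_{k-1}(y)&\text{otherwise}.\end{cases}\]
By induction, $f_k\equiv x_R$ on $E_R$ for each $R\in\D_k$, and so the two formulas agree on $\partial N_R$ by (P1). Thus $f_k$ is $8$-Lipschitz on each of finitely many closed sets covering the convex set $\Omega$, hence on $\Omega$. For $y\notin E$, the sequence $f_k(y)$ is eventually constant. For $y\in E$, it converges to $f(y)$. The pointwise limit is the desired extension. \qed

\begin{cor}\label{c:dini}
Let $\mu$ be a Radon measure on a complete doubling metric space $X$. If \eqref{e:dini} holds at $\mu$-a.e.~$x$, then $\mu$ is $m$-rectifiable. If $X$ is also geodesic, then $\mu$ is carried by countably many Lipschitz images of $[0,1]^m$.
\end{cor}

\begin{proof}
Combine Lemma \ref{l:dini}(1) and Theorem \ref{thm:param}.
\end{proof}

\section{Lipschitz images in the Heisenberg group}\label{sec:heis}

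A metric space is \emph{purely $2$-unrectifiable} if every Lipschitz image of a subset of $\R^2$ in it has zero $\Haus^2$ measure. The group $\He$ is complete, doubling and geodesic, and it is purely $2$-unrectifiable by \cite{AK}. A \emph{metric tree} is a geodesic space in which any two points are joined by a unique arc.

\begin{thm}[{Wenger and Young \cite[Theorem 5]{WY}}]\label{thm:WY}
Let $X$ be purely $2$-unrectifiable and let $f:[0,1]^m\to X$ be $1$-Lipschitz. Then there are a metric tree $T$ and $1$-Lipschitz maps $\varphi:[0,1]^m\to T$ and $\psi:T\to X$ with $f=\psi\circ\varphi$.
\end{thm}

\subsection{Two estimates on metric trees}
Let $\varphi$ be a $1$-Lipschitz map of $[0,1]^m$ onto a metric tree $T$, so that $\diam T\leq\sqrt m$. Let $\mu$ be a finitely supported probability measure on $T$. Root $T$ at $o:=\varphi(0)$. For $t\in T$, define
\[T_t:=\{x\in T:t\in[o,x]\},\qquad A(t):=\mu(T_t).\]
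Let $T^0$ be the finite subtree spanned by $o$ and the atoms of $\mu$. Its \emph{vertices} are $o$, the atoms, and its branch points. Let $\lambda$ be length measure on $T^0$. The integral $\int A^p\,d\lambda$ below is the cost used in branched transport \cite{Xia}.

\begin{lem}\label{l:gilbert}
$\int A^p\,d\lambda\lesssim_m1$.
\end{lem}

\begin{proof}
Let $\pi:\R^m\to[0,1]^m$ be the nearest point projection, and define
\[\Phi(y):=\varphi\big(\max\{0,1-|y-\pi(y)|\}\,\pi(y)\big).\]
Then $\Phi:\R^m\to T$ is a $(1+\sqrt m)$-Lipschitz surjection that equals $o$ outside $[-1,2]^m$. For $t\neq o$, the set $\Phi^{-1}(T_t)$ is a nonempty compact subset of $[-1,2]^m$. Let $V(t)$ be its volume. If $t'\in T_t$, then the closed $d(t,t')$-neighborhood of $T_{t'}$ lies in $T_t$. By \eqref{e:BM},
\begin{equation}\label{e:V}
V(t)^{1/m}\geq V(t')^{1/m}+c\,d(t,t'),\qquad c:=\omega_m^{1/m}/(1+\sqrt m).
\end{equation}
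We claim that
\begin{equation}\label{e:claim}
c\int_{T_t}A^p\,d\lambda\leq V(t)^{1/m}A(t)^p\quad\text{for all }t\in T^0\setminus\{o\},
\end{equation}
and argue by induction from the leaves of $T^0$, where the left side is zero. Suppose that \eqref{e:claim} holds at a vertex $t'$. On the interior of the edge leading from $t'$ toward $o$, we have $A\equiv A(t')$, so \eqref{e:claim} holds there by \eqref{e:V}. Next, let $t\neq o$ be a vertex, and suppose that \eqref{e:claim} holds on the interiors of the edges leading from $t$ away from $o$. Choose a point $t_i$ inside each of these edges. The sets $T_{t_i}$ are disjoint subsets of $T_t$, so H\"older's inequality gives
\[\sum_iV(t_i)^{1/m}A(t_i)^p\leq V(t)^{1/m}A(t)^p.\]
Letting $t_i\to t$ proves \eqref{e:claim} at $t$. The same argument at $o$, with $3^m$ in place of $V(t)$, yields $c\int A^p\,d\lambda\leq3$.
\end{proof}

\begin{lem}\label{l:energy}
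Computed in $T$, we have $I(\mu)\lesssim_m\diam T+\int A^p\,d\lambda$.
\end{lem}

\begin{proof}
For $0<\alpha\leq1$, let $r_\alpha(x):=\inf\{r\geq0:\mu(B(x,r))\geq\alpha\}$. Sorting the radii by the dyadic size of $\mu(B(x,r))$ shows that, at each atom $x$,
\begin{equation}\label{e:layer}
U_\mu(x)\leq\diam T+\sum_{j\geq0}2^{(j+1)/m}r_{2^{-j}}(x).
\end{equation}
Fix $\alpha$ and consider the subtree $\Gamma:=\{t\in T^0:A(t)\geq\alpha\}$, which contains $o$. For an atom $x$, the distance to $\Gamma$ is the length of $[o,x]\cap\{A<\alpha\}$. Thus $\int\dist(x,\Gamma)\,d\mu=\int_{\{A<\alpha\}}A\,d\lambda$. Call an atom $x$ \emph{near} if $\dist(x,\Gamma)<r_\alpha(x)/20$. The other atoms contribute at most $20\int_{\{A<\alpha\}}A\,d\lambda$ to $\int r_\alpha\,d\mu$.

Select near atoms $x_i$ greedily, in decreasing order of $r_i:=r_\alpha(x_i)>0$, so that the balls $B(x_i,r_i/10)$ are disjoint. Each near atom $x$ then lies in some $B(x_i,r_i/5)$ with $r_\alpha(x)\leq r_i$. These balls have measure less than $\alpha$, so the near atoms contribute at most $\alpha\sum r_i$. If just one atom is selected, then $\sum r_i\leq\diam T$. If more are selected, then the connected set $\Gamma$ meets each $B(x_i,r_i/20)$ and leaves $B(x_i,r_i/10)$, so that $\sum r_i\leq20\lambda(\Gamma)$. Altogether,
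\[\int r_\alpha\,d\mu\leq\alpha\diam T+20\int\min\{A,\alpha\}\,d\lambda.\]
Insert this in \eqref{e:layer}, and use $\sum_{j\geq0}2^{j/m}\min\{A,2^{-j}\}\lesssim_mA^p$.
\end{proof}

\subsection{The characterization (Proof of Theorem \ref{thm:heis})}
Let $X$ be any complete, doubling, geodesic, purely $2$-unrectifiable space. Suppose that $K\subset f([0,1]^m)\subset X$ is compact with $\diam K>0$. We show that $M_m(K)\lesssim\Lip f$. After rescaling the metric, $\Lip f=1$. Factor $f=\psi\circ\varphi$ by Theorem \ref{thm:WY}, and replace $T$ by the image of $\varphi$.

Let $\mu'$ be a finitely supported probability measure on $K$. Lifting each atom, we obtain a finitely supported measure $\mu$ on $T$ whose image under $\psi$ is $\mu'$. Since $\psi$ is $1$-Lipschitz, $\mu'(B(\psi(x),r))\geq\mu(B(x,r))$ and $\diam K\leq\diam T$. Hence $I(\mu')\leq I(\mu)\lesssim1$ by Lemmas \ref{l:gilbert} and \ref{l:energy}. Proposition \ref{p:equiv} now gives $M_m(K)\lesssim1$.

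Together with Theorem \ref{thm:param}, this proves the statement about sets. In particular, every Lipschitz image of $[0,1]^m$ in $X$ has finite $M_m$. The statement about measures follows from Lemma \ref{l:dini}(2) and Corollary \ref{c:dini}. \qed

\section{Lipschitz images in Euclidean space}\label{sec:euclid}

In this section, implicit constants depend only on $m$ and $n$. Let $K\subset\R^n$ be compact with $\diam K>0$, and adopt the notation of \S\ref{sec:cubes}. For $Q\in\D$, define
\[\zeta(Q):=\inf_S\,\sup_{y\in S}\frac{\dist(y,K)}{\ell(Q)}\in[0,1/2],\]
where $S$ ranges over the segments of length $\ell(Q)$ in $B(x_Q,5\ell(Q))$. This number measures how far $K$ is from containing a segment near $Q$. The following necessary condition holds without any assumption on $K$.

\begin{prop}\label{p:zeta}
If $K\subset f([0,1]^m)$ for a Lipschitz map $f:[0,1]^m\to\R^n$, then $\Lambda(\zeta^2\ell)\lesssim\Lip f$.
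\end{prop}

\subsection{An estimate for curves}
For a dyadic cube $\Delta\subset\R^n$ of side $s(\Delta)$, let $\beta_\Gamma(\Delta)$ be the infimum over lines $W$ of $\sup_{y\in\Gamma\cap3\Delta}\dist(y,W)/s(\Delta)$, taken to be zero if $\Gamma\cap3\Delta$ is empty. The theorem of Jones \cite{Jones} and Okikiolu \cite{Ok} asserts that every rectifiable curve $\Gamma\subset\R^n$ satisfies
\begin{equation}\label{e:jones}
\sum_\Delta\beta_\Gamma(\Delta)^2s(\Delta)\lesssim\Haus^1(\Gamma).
\end{equation}
Say that $\Gamma$ \emph{crosses} $Q\in\D$ if it meets $B(x_Q,2\ell(Q))$ and is not contained in $B(x_Q,4\ell(Q))$.

\begin{lem}\label{l:curve}
For every rectifiable curve $\Gamma$, we have $\sum_{\Gamma\text{ crosses }Q}\zeta(Q)^2\ell(Q)\lesssim\Haus^1(\Gamma)$.
\end{lem}

\begin{proof}
Suppose that $\Gamma$ crosses $Q$, and write $\ell=\ell(Q)$. There is a subcurve $\Gamma_Q\subset B(x_Q,4\ell)$ of diameter at least $2\ell$. Let $\beta_Q\ell$ be the least width such that $\Gamma_Q$ lies within $\beta_Q\ell$ of a line $W$, and let $\delta_Q\ell:=\max_{y\in\Gamma_Q}\dist(y,K)\leq4\ell$. If $\beta_Q\leq1/2$, then the projection of $\Gamma_Q$ onto $W$ is a segment of length at least $\ell$ in $B(x_Q,5\ell)$, each point of which is within $(\beta_Q+\delta_Q)\ell$ of $K$. Thus, in all cases, $\zeta(Q)\leq\beta_Q+\delta_Q$.

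Choose a dyadic cube $\Delta\ni x_Q$ with $4\ell\leq s(\Delta)<8\ell$. Then $\beta_Q\leq8\beta_\Gamma(\Delta)$, and each $\Delta$ is chosen a bounded number of times. So $\sum\beta_Q^2\ell(Q)\lesssim\Haus^1(\Gamma)$ by \eqref{e:jones}.

Next, let $y_0\in\Gamma_Q$ attain the maximum that defines $\delta_Q$. The set $\Gamma_Q\cap B(y_0,\delta_Q\ell/4)$ has length at least $\delta_Q\ell/4$, and on it $\dist(\cdot,K)\geq3\delta_Q\ell/4$. Hence
\[\delta_Q^2\,\ell(Q)\lesssim\int_{\Gamma\cap B(x_Q,4\ell(Q))}\frac{\dist(y,K)}{\ell(Q)}\,d\Haus^1(y).\]
A given point $y$ lies in boundedly many of the balls $B(x_Q,4\ell(Q))$ in each generation, and only when $\dist(y,K)\leq4\ell(Q)$. Summing a geometric series, we get $\sum\delta_Q^2\ell(Q)\lesssim\Haus^1(\Gamma)$.
\end{proof}

\subsection{From curves to cubes (Proof of Theorem \ref{thm:porous})}

\begin{proof}[Proof of Proposition \ref{p:zeta}]
Assume that $\Lip f=1$, and write $a:=\zeta^2\ell$. With $\pi$ the nearest point projection onto $[0,1]^m$ and $e$ a unit vector in $\R^n$, extend $f$ to the $2$-Lipschitz map
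\[F(y):=f(\pi(y))+|y-\pi(y)|\,e,\qquad y\in\R^m.\]
For $Q\in\D$, let $\Omega_Q:=\{y:|F(y)-x_Q|<2\ell(Q)\}$. These sets are open and bounded, $|\Omega_K|\lesssim1$, and each $\Omega_Q$ contains an open ball of radius $\ell(Q)$. We claim that
\begin{equation}\label{e:carleson}
\sigma(Q):=\sum_Ra(R)|\Omega_R|^p\leq C|\Omega_Q|,
\end{equation}
where $R$ ranges over $Q$ and its descendants, and $C=C(m,n)$.

The term $R=Q$ is harmless, since $a(Q)\leq\ell(Q)\lesssim|\Omega_Q|^{1/m}$. For a proper descendant $R$, we have $B(x_R,4\ell(R))\subset B(x_Q,\frac32\ell(Q))$, and in particular $\Omega_R\subset\Omega_Q$. Let $Z\subset\R^m$ be a line. The set $Z\cap\Omega_Q$ is a countable union of disjoint bounded open intervals $J$. Each curve $F(\overline J)$ has length at most $2\Haus^1(J)$, and its endpoints are at distance $2\ell(Q)$ from $x_Q$. If $Z$ meets $\Omega_R$, then one of these curves crosses $R$. By Lemma \ref{l:curve},
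\[\sum_{R\,:\,Z\cap\Omega_R\neq\emptyset}a(R)\lesssim\Haus^1(Z\cap\Omega_Q),\]
the sum being over proper descendants of $Q$. Let $\Pi_i:\R^m\to\R^{m-1}$ omit the $i$-th coordinate. Integrating over the lines parallel to the $i$-th axis gives $\sum_Ra(R)|\Pi_i\Omega_R|\lesssim|\Omega_Q|$. The Loomis--Whitney inequality \cite{LW} states that $|\Omega_R|^{m-1}\leq\prod_i|\Pi_i\Omega_R|$, so that $|\Omega_R|^p\leq\sum_i|\Pi_i\Omega_R|$. This proves \eqref{e:carleson}.

It follows that
\[\sigma(Q)-\sum_{R\prec Q}\sigma(R)=a(Q)|\Omega_Q|^p\geq C^{-p}a(Q)\sigma(Q)^p.\]
By concavity, $t^{1/m}-s^{1/m}\geq(t-s)/(mt^p)$ whenever $0\leq s\leq t$ and $t>0$. Hence $L:=mC^p\sigma^{1/m}$ satisfies \eqref{e:rec} wherever $\sigma(Q)>0$. Where $\sigma(Q)=0$, both sides of \eqref{e:rec} vanish. By Lemma \ref{l:tree}, $\Lambda(a)\leq L(K)\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:porous}]
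If $K$ is $\e$-porous on lines, then $\zeta\geq\e$. Propositions \ref{p:equiv} and \ref{p:zeta} give $M_m(K)\lesssim\e^{-2}\Lip f$ whenever $K\subset f([0,1]^m)$. The converse is Theorem \ref{thm:param}.

Lipschitz maps from subsets of $[0,1]^m$ into $\R^n$ extend to the cube, and porosity on lines passes to closures and subsets. Thus an $m$-rectifiable measure as in the statement is carried by countably many compact sets with finite $M_m$, and Lemma \ref{l:dini}(2) gives \eqref{e:dini}. The converse is Corollary \ref{c:dini}.
\end{proof}

\section{Densities and doubling measures}\label{sec:density}

Fix $2\leq m<n$. From now on, cubes are the half-open $b$-adic cubes of $\R^n$ for an integer $b\geq2$, and $Q_k(x)$ is the one of side $b^{-k}$ that contains $x$.

\subsection{Rectifiability (Proof of Theorem \ref{thm:doubling}(1))}
Take $b=2$. Since $\mu$ is doubling, there is $C_\mu\geq1$ such that $\mu(R)\geq\mu(Q)/C_\mu$ whenever $R\prec Q$. Moreover, $\mu(B(x,r))$ is comparable to $\mu(Q_k(x))$ when $2^{-k-1}\leq r\leq2^{-k}$. For $k\geq1$, let $h_k:=2^{-km}k^{m-1}$, so that $2^{-m}\leq h_{k+1}/h_k\leq1$. Choose $\gamma\in(1/2,1)$ with $C_\mu^{1-\gamma}\leq4/3$. For a cube $Q$ of generation $k$, set
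\[\theta(Q):=\mu(Q)/h_k,\qquad\Psi(Q):=\mu(Q)\theta(Q)^{-\gamma}=\mu(Q)^{1-\gamma}h_k^\gamma.\]
Because $n\geq m+1$,
\begin{equation}\label{e:sub}
\sum_{R\prec Q}\Psi(R)\geq2^nC_\mu^{\gamma-1}2^{-m\gamma}\Psi(Q)\geq\tfrac32\Psi(Q).
\end{equation}

Fix a cube $Q^0$ of generation $1$ and a number $\tau>0$. Let $G$ be the set of $x\in Q^0$ with $\theta(Q_k(x))\geq\tau$ for all $k\geq1$. By hypothesis, countably many such sets carry $\mu$. Let $\mathcal G_N$ be the family of cubes in $Q^0$ of generation at most $N$ that meet $G$. Let $\mathcal L_N$ consist of the children of members of $\mathcal G_N$ that are not themselves in $\mathcal G_N$. The cubes $R\in\mathcal L_N$ are disjoint and satisfy $\theta(R)\geq\tau/C_\mu$. Summing \eqref{e:sub} over $\mathcal G_N$ and cancelling, we obtain
\[\frac12\sum_{Q\in\mathcal G_N}\Psi(Q)\leq\sum_{R\in\mathcal L_N}\Psi(R)\leq(C_\mu/\tau)^\gamma\mu(Q^0).\]
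Let $N\to\infty$. It follows that $\sum_k\theta(Q_k(x))^{-\gamma}$ is integrable over $G$, hence finite at $\mu$-a.e.~$x\in G$. Put $q:=m\gamma\in(1,m)$. Its conjugate exponent $q'$ exceeds $1/p$. At each such point,
\[\sum_{k\geq1}\frac{2^{-k}}{\mu(Q_k(x))^{1/m}}=\sum_{k\geq1}\frac{k^{-p}}{\theta(Q_k(x))^{1/m}}\leq\Big(\sum_{k\geq1}\theta(Q_k(x))^{-\gamma}\Big)^{1/q}\Big(\sum_{k\geq1}k^{-pq'}\Big)^{1/q'}<\infty.\]
Thus \eqref{e:dini} holds almost everywhere, and $\mu$ is $m$-rectifiable by Corollary \ref{c:dini}. \qed

\subsection{A test for pure unrectifiability}

\begin{lem}\label{l:moat}
Let $\mu$ be a Radon measure on $\R^n$. Let $g_k,t_k>0$, with $t_{k+1}\leq t_k/2$. Suppose that
\begin{enumerate}
\item $\mu(Q)\leq Cg_k$ for all $k\geq0$ and all cubes $Q$ of generation $k$;
\item for $\mu$-a.e.~$x$, we have $\dist(x,\partial Q_k(x))\geq t_k$ for all large $k$;
\item $\sum_kt_kg_k^{-1/m}=\infty$.
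\end{enumerate}
Then $\mu$ is purely $m$-unrectifiable.
\end{lem}

\begin{proof}
Otherwise, after dilating the domain, there are a compact set $E\subset\R^m$ and a $1$-Lipschitz map $f:E\to\R^n$ with $\mu(f(E))>0$. Choose a cube $Q^0$, of generation $k_0$, and a compact set $K\subset f(E)\cap Q^0$ with $\mu(K)>0$, such that the inequality in (2) holds for all $x\in K$ and $k\geq k_0$. The cubes in $Q^0$ that meet $K$ form a tree. For such a cube $Q$ of generation $k$, let
\[\Omega_Q:=\{y\in\R^m:\dist(y,f^{-1}(K\cap Q))<t_k\}.\]
If $Q$ and $Q'$ are distinct cubes of generation $k$ in the tree, then $\dist(K\cap Q,K\cap Q')\geq2t_k$. Therefore $\Omega_Q\cap\Omega_{Q'}=\emptyset$. Also, $\Omega_Q$ contains the open $(t_k/2)$-neighborhood of $\bigcup_{R\prec Q}\Omega_R$. By \eqref{e:BM}, the function $L(Q):=|\Omega_Q|^{1/m}$ satisfies \eqref{e:rec} with $a(Q)=\omega_m^{1/m}t_k/2$. Applying Lemma \ref{l:tree}(1) to the flow $\mu(K\cap Q)/\mu(K)$ and using (1), we get
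\[\infty>\sum_{k\geq k_0}t_k\sum_{Q\text{ of generation }k}\mu(K\cap Q)^p\geq\mu(K)\sum_{k\geq k_0}t_k(Cg_k)^{-1/m}.\]
This contradicts (3).
\end{proof}

\subsection{Examples (Proofs of Theorems \ref{thm:gauge} and \ref{thm:doubling}(2))}
Fix $b\geq4$ with $(b-2)^n\geq b^m$. Call a child of a cube $Q$ \emph{outer} if its closure meets $\partial Q$, and \emph{inner} otherwise. Let $0\leq\e\leq b^{-n}/2$, and let $(g_k)$ satisfy
\begin{equation}\label{e:g}
g_0=1,\qquad b^{-m}g_k\leq g_{k+1}\leq g_k.
\end{equation}
Give each unit cube mass $1$. For a cube $Q$ of generation $k$, write $\theta(Q):=\mu(Q)/g_k$ and distribute its mass as follows.
\begin{itemize}
\item If $\theta(Q)>1$, give each outer child mass $\e\mu(Q)$, and divide the rest equally among the inner children.
\item If $\theta(Q)\leq1$, pick one inner child. Give every other child mass $\e\mu(Q)$, and give the rest to the chosen child.
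\end{itemize}
Giving all outer children the same share is a standard device for making a measure doubling (cf.~\cite{GKS,KRS,BS25}). The dependence on $\theta$ serves to keep $\mu(Q)$ close to $g_k$.

At each step, the outer children together receive a fraction at most $b^n\e\leq1/2$ of the mass. So almost every nested sequence of cubes contains infinitely many inner cubes, and the rule defines a Radon measure $\mu$ that gives no mass to the faces of cubes. Every child receives a fraction at least $\e$. Under the first rule, every child receives a fraction at most $b^{-m}$, so that $\theta$ does not increase. Under the second rule, $\theta$ increases by a factor at most $b^m$. Hence
\begin{equation}\label{e:upper}
\mu(Q)\leq b^mg_k\quad\text{for all cubes $Q$ of generation $k$}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:gauge}]
If the integral converges, then (1) follows from Corollary \ref{c:dini}. Suppose that it diverges. Take $\e=0$ and $g_k:=h(b^{-k})/h(1)$, which satisfies \eqref{e:g}. Among the cubes of positive mass, $\theta$ does not decrease under the second rule, and it stays above $(b-2)^{-n}$ under the first. Thus $\mu(Q_k(x))\geq(b-2)^{-n}g_k$ for all $k$ at $\mu$-a.e.~$x$. Since $h(r)/r^m$ is nonincreasing, this gives $\liminf_{r\downarrow0}\mu(B(x,r))/h(r)>0$.

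Only inner children receive mass, so $\dist(x,\partial Q_k(x))\geq t_k:=b^{-k-1}$ almost everywhere. The divergence of the integral means that $\sum t_kg_k^{-1/m}=\infty$. By \eqref{e:upper} and Lemma \ref{l:moat}, $\mu$ is purely $m$-unrectifiable, and (1) fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:doubling}(2)]
Choose $\beta'>0$ and $\alpha$ with $\beta<\beta'<\alpha-1<m-1$. Choose $\gamma\in(0,1)$ with $\gamma(\alpha-\beta')>1$, and put $\delta:=1-\alpha/m>0$. Let
\[g_k:=b^{-km}(k+1)^\alpha.\]
Then \eqref{e:g} holds, and in fact $g_{k+1}\leq(2/b)^mg_k$. Take $\e>0$ so small that
\[b^n\e\leq\min\{1/2,\,b^{-2/\delta}\}\qquad\text{and}\qquad\kappa:=(2/b)^{m\gamma}(1+b^n\e^{1-\gamma})<1.\]

\emph{The measure is doubling.} Consider two distinct cubes of the same generation whose closures meet. In the first generation in which their ancestors differ, those ancestors are siblings or unit cubes, so the ratio of their masses is at most $1/\e$. In each later generation, the two ancestors touch and have different parents. Both are therefore outer, and the ratio does not change. Thus adjacent cubes have comparable masses, as do parents and children. Since unit cubes have mass $1$, it follows that $\mu$ is doubling.

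\emph{The density is large.} Fix a unit cube $Q^0$. Let $Y_k$ be the sum of $\mu(Q)\theta(Q)^{-\gamma}=\mu(Q)^{1-\gamma}g_k^\gamma$ over the cubes $Q\subset Q^0$ of generation $k$. If $\theta(Q)\leq1$, then the children of $Q$ contribute at most $\kappa\mu(Q)\theta(Q)^{-\gamma}$ to $Y_{k+1}$. If $\theta(Q)>1$, then each child has $\theta\geq\e$, so they contribute at most $\e^{-\gamma}\mu(Q)$. Hence $Y_{k+1}\leq\kappa Y_k+\e^{-\gamma}$, and $(Y_k)$ is bounded. By Markov's inequality,
\[\mu\{x\in Q^0:\theta(Q_k(x))<(k+1)^{\beta'-\alpha}\}\leq Y_k\,(k+1)^{-\gamma(\alpha-\beta')},\]
which is summable. By the Borel--Cantelli lemma, at $\mu$-a.e.~$x$ we have $\mu(Q_k(x))\geq b^{-km}(k+1)^{\beta'}$ for all large $k$. As $\beta'>\beta$, the limit in the statement is infinite.

\emph{The measure is purely $m$-unrectifiable.} Let $j_k:=\lfloor\delta\log_b(k+1)\rfloor+1$. The set of $x\in Q^0$ for which $Q_{k+1}(x),\dots,Q_{k+j_k}(x)$ are all outer has measure at most $(b^n\e)^{j_k}\leq(k+1)^{-2}$. If one of these cubes is inner, then
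\[\dist(x,\partial Q_k(x))\geq b^{-k-j_k}\geq b^{-k-1}(k+1)^{-\delta}=:t_k.\]
By the Borel--Cantelli lemma, hypothesis (2) of Lemma \ref{l:moat} holds. Hypothesis (1) is \eqref{e:upper}. Finally, $t_kg_k^{-1/m}=b^{-1}(k+1)^{-1}$, so (3) holds too. Therefore, $\mu$ is purely $m$-unrectifiable.
\end{proof}

\end{document}
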